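\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\FIW}{\mathrm{FI}_{\mathcal{W}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bw}{\mathbf{w}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{IntroNoeth}{Theorem \ref{Noeth}}
\newtheorem*{IntroEqns}{Theorem \ref{Eqns}}
\newtheorem*{IntroStab}{Corollary \ref{Stab}}
\theoremstyle{definition}
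\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\title{The Noetherian property and stable equations\\ for algebras of minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the algebras generated by the minors of a generic matrix as the matrix grows. We prove that they are Noetherian as twisted commutative algebras over $\C$, as are the Rees algebras of determinantal ideals and their symmetric and Pfaffian counterparts. These algebras have unbounded rank and generators of arbitrarily large degree. It follows that each of their syzygy modules is uniformly representation stable for all three families of classical Weyl groups.

We also find all minimal relations among the $t\times t$ minors of a generic matrix, for every $t$ and every size of matrix. They are quadrics and cubics, as conjectured by Bruns, Conca and Varbaro, but for $t\geq 4$ there are cubics beyond the conjectured ones. Together with the linear syzygies, these relations define the Rees algebra. Thus every generic determinantal ideal is of fiber type.
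\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Representation stability rests on Noetherian theorems. Submodules of finitely generated $\FIW$--modules are finitely generated, where $\W_n$ is the symmetric group \cite{CEF,CEFN} or any family of classical Weyl groups \cite{Wi}. As a result, each graded piece of a suitable sequence of algebras is described by a finite amount of data.

These theorems treat one graded piece at a time. They do not bound the degrees of the relations of the algebras, or of the higher syzygies. Such bounds would follow if every finitely generated \emph{twisted commutative algebra} (tca) in characteristic zero were Noetherian. This is a central open question of the subject \cite{NSS}, and we do not settle it in general. We settle it for a classical family with generators of every degree, and for the main members of that family we find the equations exactly.

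\begin{IntroNoeth}{\bf (Algebras of minors are Noetherian).}
For every $t$, the algebra generated by the $t$--minors of a generic matrix is a Noetherian tca. So is the Rees algebra of the ideal of $t$--minors, and so is the multigraded algebra generated by the minors of any finite list of sizes. The same holds for minors of symmetric matrices and for Pfaffians.
\end{IntroNoeth}

\subsection{Algebras of minors}

We work over $\C$. Let $V$ and $W$ be vector spaces, and let $\bS_\lambda$ denote the Schur functor of a partition $\lambda$. Let $S$ be the ring generated by the entries of a matrix $X$ of one of three kinds. In each case $S=\bigoplus_\lambda S[\lambda]$, with $S[\lambda]$ irreducible of degree $|\lambda|$ in the entries.

\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
$X$ & $S$ & $S[\lambda]$ & $R_t:=S[(1^t)]$ \\ \hline
generic & $\Sym(V\otimes W)$ & $\bS_\lambda V\otimes\bS_\lambda W$ & $t$--minors\\
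symmetric & $\Sym(\Sym^2V)$ & $\bS_{(2\lambda_1,2\lambda_2,\ldots)}V$ & $t$--minors\\
skew & $\Sym(\bigwedge^2V)$ & $\bS_{(\lambda_1,\lambda_1,\lambda_2,\lambda_2,\ldots)}V$ & $2t$--Pfaffians\\ \hline
\end{tabular}
\end{center}
In the skew case we use ``$t$--minor'' to mean ``$2t$--Pfaffian''. Let $I_t\subseteq S$ be the ideal generated by $R_t$.

\begin{defn}{\bf (The algebra $B(\bt)$).}
For a list $\bt=(t_1,\ldots,t_s)$ of positive integers, $B(\bt)$ is the subalgebra of $S[\tau_1,\ldots,\tau_s]$ generated by $R_{t_1}\tau_1,\ldots,R_{t_s}\tau_s$.
\end{defn}

\begin{example}
The algebra $A_t:=B(t)$ is the subalgebra of $S$ generated by the $t$--minors. The algebra $\cR_t:=B(t,1)$ is the Rees algebra $\bigoplus_a I_t^a$.
\end{example}

\subsection{The relations among minors}

Let $X$ be generic. The relations among the maximal minors of $X$ are generated by the Pl\"ucker quadrics. For smaller minors, Bruns--Conca--Varbaro \cite{BCV} found further quadrics and certain cubics, and conjectured that these generate. The case $t=2$ was proved in \cite{HPPRS}. To our knowledge, for $t\geq3$ no bound independent of the size of $X$ was known for the degrees of the minimal relations.

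Write $\alpha'$ for the transpose of a partition $\alpha$, and set
$$[\alpha\,|\,\tilde\alpha]:=\bS_{\alpha'}V\otimes\bS_{\tilde\alpha'}W.$$
This is zero exactly when $\alpha_1>\dim V$ or $\tilde\alpha_1>\dim W$. Its \emph{mirror image} is $[\tilde\alpha\,|\,\alpha]$. Give $P=\Sym(R_t\oplus R_1)$ the bigrading with $R_t$ in bidegree $(1,0)$ and $R_1$ in bidegree $(0,1)$.

\begin{IntroEqns}{\bf (The equations of $\cR_t$ and $A_t$).}
Let $t\geq2$. The space of minimal generators of the kernel of $P\to\cR_t$ is the direct sum of the following representations and their mirror images, each taken once:
\begin{enumerate}
\item[(a)] $[t+1\,|\,t,1]$, in bidegree $(1,1)$;
\item[(b)] $[t+u,\,t-u\,|\,t+v,\,t-v]$ for $0\leq v<u\leq t$ with $u\equiv v \pmod 2$, in bidegree $(2,0)$;
\item[(c)] $[t+u,\,t+v,\,t-u-v\,|\,t+u+v,\,t-v,\,t-u]$ for $1\leq v\leq u$ with $u+v\leq t$, in bidegree $(3,0)$.
\end{enumerate}
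The representations in (b) and (c), with their mirror images, are the minimal relations of $A_t$.
\end{IntroEqns}

In particular $I_t$ is of \emph{fiber type}: its Rees algebra is defined by its linear syzygies and the relations of $A_t$.

The cubics of \cite{BCV} are those in (c) with $u-v\leq1$. Their conjecture is therefore correct about the degrees for all $t$, and correct about the list for $t\leq3$. For $t\geq4$ the list must be enlarged. The first new relation is $[7,5\,|\,8,3,1]$, among the $4$--minors of a $7\times8$ matrix.

\subsection{An application: stability of syzygies}

Take $V=W=\C^n$, with $\W_n=S_n$, $B_n$ or $D_n$ acting by (signed) permutation matrices. Let $R=\bigoplus_k R_{t_k}\tau_k$ be the space of generators of $B(\bt)$.

\begin{IntroStab}{\bf (Syzygies are representation stable).}
For each $i$, the spaces $\Tor_i^{\Sym(R)}(B(\bt),\C)$ vanish above a degree independent of $n$. They form a finitely generated $\FIW$--module, they are uniformly representation stable, and their dimension is a polynomial in $n$.
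\end{IntroStab}

\subsection{Remarks on the proofs}

\noindent{\bf Relations and commutants.\quad} The dual of the degree $m$ piece of $A_t$ is the commutant of the algebra $\End_{\GL_n}((\bigwedge^t\C^n)^{\otimes m})$. Imposing only the relations of degree $\leq k$ gives the commutant of the operators that involve $k$ tensor factors at a time. Howe duality turns the comparison of the two into a question about weight spaces of $\gl_m$, which we answer with Gelfand--Tsetlin patterns.

\medskip
\noindent{\bf Depth.\quad} For the Noetherian theorem we measure how far a Young diagram is from the boundary of the set of diagrams occurring in $B(\bt)$. Near the boundary a module is controlled by an algebra of smaller minors. Far from the boundary it is controlled by a module over $S$.

\subsection{Relationship to earlier work}

\noindent{\bf Twisted commutative algebras.\quad} Snowden \cite{Sn1} proved the Noetherian property for tca's generated in degree one. His argument applies whenever the diagrams that occur have a bounded number of rows. Nagpal--Sam--Snowden \cite{NSS} proved the property for the three algebras $S$, and our proof uses their theorem. Sam--Snowden \cite{SS} treated $\Sym(V\oplus\Sym^2V)$ and $\Sym(V\oplus\bigwedge^2V)$. Draisma \cite{Dr} proved a topological version for all finitely generated tca's, which Snowden \cite{Sn2} extended to equivariant primes. Both argue by splitting off a finite dimensional subspace of $V$, as we do in Lemma \ref{Shallow}. In characteristic two the Noetherian property fails \cite{Ga}.

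\medskip
\noindent{\bf Relations among minors.\quad} The relations in (a) are the classical linear syzygies. Those in (b), and those in (c) with $u-v\leq 1$, are described in \cite{BCV}. Huang--Perlman--Polini--Raicu--Sammartano \cite{HPPRS} proved Theorem \ref{Eqns} for $t=2$, including the fiber type property. Rees algebras of ideals of maximal minors were treated by Eisenbud--Huneke \cite{EH}.

\medskip
\noindent{\bf Commutants and weight spaces.\quad} The duality between algebras of matrix coefficients and commutants is standard in the theory of Schur algebras; see \cite{Do}. Millson--Toledano Laredo \cite{MT} studied the algebra generated by the quadratic operators $E_{ij}E_{ji}$ on weight spaces. They used Gelfand--Tsetlin bases, proved irreducibility for $\mathfrak{sl}_3$, and identified the Chevalley involution as an obstruction in general. Proposition \ref{Pairs} is close to their work. Proposition \ref{Triples} shows that, on zero weight spaces, adding cubic operators removes every obstruction.

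\section{Background}

\subsection{Twisted commutative algebras}

By a \emph{representation} we mean a polynomial functor of $V$, or of the pair $(V,W)$. Equivalently, we take the spaces infinite dimensional and consider polynomial representations of their general linear groups. Representations are semisimple, and a \emph{component} is an irreducible subrepresentation. Evaluation on finite dimensional spaces is exact and respects tensor products.

A \emph{tca} is a commutative algebra $A$ in this category. All modules and ideals are equivariant. A module is \emph{finitely generated} if it is a quotient of $A\otimes E$ with $E$ of finite length. We call $A$ \emph{Noetherian} if every submodule of a finitely generated module is finitely generated.

\begin{thm}\label{NSSthm}{\bf (Nagpal--Sam--Snowden \cite{NSS}).}
Each of the three algebras $S$ is Noetherian.
\end{thm}

\begin{lem}\label{Perm}{\bf (Permanence).}
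If $A$ is Noetherian, then so are its quotients and the algebra $A[z]$, where $z$ is an invariant variable. If $A$ has an equivariant $\Z$--grading, then $A_0$ is Noetherian.
\end{lem}

\begin{proof}
The claim for quotients is clear. For $A[z]$, Hilbert's proof applies, since the leading coefficients of a submodule of $A[z]\otimes E$ form an ascending chain of submodules of $A\otimes E$. Finally, an $A_0$--submodule $M\subseteq A_0\otimes E$ is the degree zero part of $AM$.
\end{proof}

\subsection{Products of minors}

Set $\gamma_j(\lambda)=\sum_{i>j}\lambda_i$ and $x_+=\max(x,0)$. The next theorem is due to De Concini--Eisenbud--Procesi \cite{DEP} in the generic case, Abeasis \cite{Ab} in the symmetric case, and Abeasis--Del Fra \cite{AD} in the skew case.

\begin{thm}\label{Products}{\bf (Products of minors).}
The product $R_{w_1}\cdots R_{w_m}\subseteq S$ is the sum of those $S[\lambda]$ with $|\lambda|=\sum_i w_i$ and
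$$\gamma_j(\lambda)\geq\sum_i(w_i-j)_+\qquad\text{for all }j\geq1.$$
In particular, $S/I_t$ is the sum of the $S[\lambda]$ such that $\lambda$ has fewer than $t$ rows.
\end{thm}

\subsection{Representations of $\gl_m$}\label{GT}

Let $E_{ij}$ be the standard basis of $\gl_m$. Let $L(\alpha)$ be the irreducible module with highest weight $\alpha=(\alpha_1\geq\cdots\geq\alpha_m)\in\Z^m$, and let $L(\alpha)[\bw]$ be its weight space of weight $\bw$. The space $L(\alpha)[t,\ldots,t]$ is nonzero if and only if $|\alpha|=mt$.

\medskip
\noindent{\bf Gelfand--Tsetlin bases.\quad} Write $\beta\prec\alpha$ if $\beta\in\Z^{m-1}$ and $\alpha_i\geq\beta_i\geq\alpha_{i+1}$ for all $i$. The restriction of $L(\alpha)$ to $\gl_{m-1}$ is $\bigoplus_{\beta\prec\alpha}L(\beta)$. Iterating gives a basis of weight vectors indexed by \emph{patterns} $\cdots\prec\gamma\prec\beta\prec\alpha$.

The operator $E_{m-1,m}$ sends a pattern to a linear combination of the valid patterns obtained by adding $1$ to one entry of $\beta$, and every such pattern has nonzero coefficient. The same holds for $E_{m,m-1}$, subtracting $1$. See \cite[Section 2]{Mo}.

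\medskip
\noindent{\bf Casimir elements.\quad} The element $C_k=\sum E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ki_1}$ is central. It acts on $L(\alpha)$ by $\sum_i(\alpha_i-i)^k$ plus a polynomial in the lower power sums of the numbers $\alpha_i-i$.

\medskip
\noindent{\bf Skew Howe duality.\quad} The images of $\C[\GL_n]$ and $\mathcal U(\gl_m)$ in the endomorphisms of $\bigwedge(\C^n\otimes\C^m)$ are each other's commutants \cite{Ho}. Taking the weight space of weight $\bw$ gives
\begin{equation}\label{Howe}
{\textstyle\bigwedge^{w_1}}\C^n\otimes\cdots\otimes{\textstyle\bigwedge^{w_m}}\C^n\;\cong\;\bigoplus_\alpha\bS_{\alpha'}\C^n\otimes L(\alpha)[\bw],
\end{equation}
where $\alpha$ runs over partitions with at most $m$ parts.

\section{Local operators on weight spaces}

\subsection{Separating families}

For $I\subseteq\{1,\ldots,m\}$, let $\gl_I$ be the span of the $E_{ij}$ with $i,j\in I$. Let $\cZ_I$ be the weight zero part of its enveloping algebra. For a family $\cF$ of subsets, let $\cZ(\cF)$ be the algebra generated by the $\cZ_I$ with $I\in\cF$. It acts on every weight space.

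\begin{defn}{\bf (Separation).}
The family $\cF$ \emph{separates} a weight $\bw\in\Z_{\geq0}^m$ if the nonzero spaces $L(\alpha)[\bw]$, for $\alpha$ a partition, are simple and pairwise nonisomorphic $\cZ(\cF)$--modules.
\end{defn}

For $m\leq1$ every family separates. Now let $m\geq 2$, write $\bw^-=(w_1,\ldots,w_{m-1})$, and suppose $L(\alpha)[\bw]\neq0$. Call $\beta$ a \emph{predecessor} of $\alpha$ if $\beta\prec\alpha$ and $L(\beta)[\bw^-]\neq0$. Then
\begin{equation}\label{Branch}
L(\alpha)[\bw]=\bigoplus_{\text{predecessors }\beta}L(\beta)[\bw^-].
\end{equation}
Two predecessors are \emph{linked} if they differ by a root $\epsilon_i-\epsilon_j$ and have a common predecessor, with respect to $\bw^-$. This defines a graph on the predecessors of $\alpha$. If $m=2$, the graph is a single vertex.

\begin{lem}\label{Step}{\bf (The inductive step).}
Suppose that $\{m-1,m\}\in\cF$, and that the members of $\cF$ contained in $\{1,\ldots,m-1\}$ separate $\bw^-$.
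\begin{enumerate}
\item If the graph of $\alpha$ is connected, then $L(\alpha)[\bw]$ is a simple $\cZ(\cF)$--module.
\item If $L(\alpha)[\bw]\cong L(\tilde\alpha)[\bw]$ as $\cZ(\cF)$--modules, then $\alpha$ and $\tilde\alpha$ have the same predecessors.
\end{enumerate}
\end{lem}

\begin{proof}
By hypothesis the summands of (\ref{Branch}) are simple and pairwise nonisomorphic over a subalgebra of $\cZ(\cF)$. This proves (2). It also shows that every submodule is a sum of some of these summands.

Let $\beta$ and $\tilde\beta=\beta+\epsilon_i-\epsilon_j$ be linked, with common predecessor $\gamma$. Choose a pattern of weight $\bw$ with top rows $\alpha,\beta,\gamma$. Replacing $\beta$ by $\tilde\beta$ gives a second pattern of weight $\bw$.

Consider the matrix entry of $E_{m-1,m}E_{m,m-1}\in\cZ(\cF)$ from the first pattern to the second. The only possible intermediate row is $\beta-\epsilon_j$, the entrywise minimum of $\beta$ and $\tilde\beta$. This row is valid, because the interlacing conditions constrain each entry separately. The matrix entry is therefore a product of two nonzero numbers. So a submodule containing the summand of $\beta$ contains that of $\tilde\beta$, which proves (1).
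\end{proof}

\begin{lem}\label{Conn}{\bf (Connectivity for constant weights).}
If $w_1=\cdots=w_{m-1}=t$, then the graph of $\alpha$ is connected.
\end{lem}

\begin{proof}
We may assume $m\geq3$. Subtracting $t$ from all entries of all weights, we may also assume $t=0$. The predecessors are then the integer points of the box $\prod_k[\alpha_{k+1},\alpha_k]$ with coordinate sum $0$. Any two of them are joined within this set by a sequence of steps $\epsilon_i-\epsilon_j$. It remains to show that each step is a link.

Let $\beta^+$ and $\beta^-$ be the entrywise maximum and minimum of two predecessors differing by a root. These are weakly decreasing sequences with sums $1$ and $-1$, so $\beta_1^+\geq1$ and $\beta^-_{m-1}\leq-1$. We need $\gamma\in\Z^{m-2}$ with sum $0$ and
$$\beta^+_{k+1}\leq\gamma_k\leq\beta^-_k\qquad\text{for all }k.$$
Each of these intervals contains $\alpha_{k+1}$. The possible sums of $\gamma$ are thus all integers from $1-\beta_1^+\leq0$ to $-1-\beta^-_{m-1}\geq0$.
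\end{proof}

\subsection{Constant weights}

\begin{prop}\label{Triples}{\bf (Triples separate).}
The subsets of size at most $3$ separate $(t,\ldots,t)\in\Z^m_{\geq 0}$, for all $m$ and $t$.
\end{prop}

\begin{proof}
We use induction on $m$. Simplicity follows from Lemmas \ref{Step} and \ref{Conn}. Suppose that $\alpha$ and $\tilde\alpha$ give isomorphic modules. They have the same set $\mathcal B$ of predecessors. Subtract $t$ from all entries, so that $|\alpha|=|\tilde\alpha|=0$. We claim that
\begin{equation}\label{Extremes}
\max_{\beta\in\mathcal B}\beta_i=\alpha_i\ \text{ if }\alpha_{i+1}\geq0,\qquad
\min_{\beta\in\mathcal B}\beta_i=\alpha_{i+1}\ \text{ if }\alpha_i\leq0,
\end{equation}
and likewise for $\tilde\alpha$.

For the first formula, start from the corner $(\alpha_2,\ldots,\alpha_m)$ of the box and raise the $i$th entry to $\alpha_i$. The sum is now $-\alpha_1+\alpha_i-\alpha_{i+1}\leq0$. Raising all the other entries to their maxima would make it $-\alpha_m\geq0$, so at some stage it equals $0$. The second formula is symmetric.

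Choose $p,\tilde p\in\{1,\ldots,m-1\}$ with $\alpha_p\geq0\geq\alpha_{p+1}$ and $\tilde\alpha_{\tilde p}\geq0\geq\tilde\alpha_{\tilde p+1}$, and with $|p-\tilde p|$ minimal. Say $p\leq\tilde p$. If $\tilde p\geq p+2$, then (\ref{Extremes}) gives
$$0\leq\tilde\alpha_{p+1}=\max_{\beta\in\mathcal B}\beta_{p+1}\leq\alpha_{p+1}\leq0.$$
Then $\alpha_{p+1}=0$, and we could replace $p$ by $p+1$. Hence $\tilde p\leq p+1$.

By (\ref{Extremes}), we have $\alpha_i=\tilde\alpha_i$ for $i<p$ and for $i>\tilde p+1$. So $\alpha$ and $\tilde\alpha$ agree outside a set of at most three positions. Each term of $C_1$, $C_2$ and $C_3$ involves at most three indices, so these elements lie in $\cZ(\cF)$. The sequences $(\alpha_i-i)$ and $(\tilde\alpha_i-i)$ therefore have the same first three power sums. These determine the remaining entries as a multiset. Both sequences are strictly decreasing, so $\alpha=\tilde\alpha$.
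\end{proof}

\begin{prop}\label{Pairs}{\bf (Pairs separate up to duality when $m=3$).}
Let $m=3$, and let $\cF$ consist of the subsets of size at most $2$. The nonzero $\cZ(\cF)$--modules $L(\alpha)[t,t,t]$ are simple. The isomorphisms between distinct ones occur exactly for the pairs of partitions
$$(t+u,\,t+v,\,t-u-v),\quad(t+u+v,\,t-v,\,t-u),\qquad 1\leq v\leq u,\quad u+v\leq t.$$
\end{prop}

\begin{proof}
Simplicity follows from Lemmas \ref{Step} and \ref{Conn} and the case $m=2$ of Proposition \ref{Triples}.

Subtract $t$ from all entries. By the Poincar\'e--Birkhoff--Witt theorem, $\cZ(\cF)$ is generated by the elements $E_{ii}$ and $E_{ij}E_{ji}$. On a zero weight space we have $E_{ii}=0$ and $E_{ij}E_{ji}=E_{ji}E_{ij}$. The automorphism $E_{ij}\mapsto-E_{ji}$ thus gives an isomorphism of $\cZ(\cF)$--modules
$$L(\alpha)[0]\cong L(\alpha^*)[0],\qquad\alpha^*=(-\alpha_3,-\alpha_2,-\alpha_1).$$

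After possibly replacing $\alpha$ by $\alpha^*$, we can write $\alpha=(u,v,-u-v)$ with $u\geq v\geq0$. Its predecessors are the weights $(j,-j)$ with $v\leq j\leq u$, and these determine $u$ and $v$. By Lemma \ref{Step}(2) there are no other isomorphisms.

Finally, $\alpha\neq\alpha^*$ exactly when $v\geq1$. Both weights become partitions on adding $t$ exactly when $u+v\leq t$.
\end{proof}

\subsection{Mixed weights}

\begin{prop}\label{Mixed}{\bf (Separating $(t^a,1^b)$).}
Let $\bw=(t,\ldots,t,1,\ldots,1)$, with $a$ entries $t$ and $b$ entries $1$. Let $\cF$ consist of all subsets of size at most $2$, together with the $3$--element subsets of $\{1,\ldots,a\}$. Then $\cF$ separates $\bw$.
\end{prop}

\begin{proof}
We use induction on $b$. The case $b=0$ is Proposition \ref{Triples}. Let $b\geq1$ and $m=a+b\geq2$. Each predecessor of $\alpha$ is obtained from $\alpha$ by removing a box.

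Suppose that $\alpha$ and $\tilde\alpha$ give isomorphic modules. By Lemma \ref{Step}(2), both are obtained by adding a box to the same partition. Since $C_1,C_2\in\cZ(\cF)$, the two boxes have the same content. Hence $\alpha=\tilde\alpha$.

It remains to show that the graph of $\alpha$ is connected. For $b=1$ this is Lemma \ref{Conn}, so let $b\geq2$. Put $\sigma(\beta)=\beta_1+\cdots+\beta_a$. By the branching rule, a partition $\beta$ of $at+c$ has the weight $(t^a,1^c)$ if and only if it contains a partition of $at$ with at most $a$ rows. This holds if and only if $\sigma(\beta)\geq at$.

If $\alpha$ has at most $a$ rows, then $\sigma(\alpha)\geq at+2$. The intersection of any two predecessors is then a common predecessor of both.

Otherwise, let $\beta^0$ be the predecessor obtained by removing the last box of the last row of $\alpha$. For any other predecessor $\beta$ we have $\sigma(\beta\cap\beta^0)=\sigma(\beta)\geq at$. So $\beta$ is linked to $\beta^0$.
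\end{proof}

\section{The equations of determinantal Rees algebras}

In this section $X$ is generic and $t\geq2$. Let $J$ be the kernel of $P\to\cR_t$. Fix a bidegree $(a,b)$, and set $m=a+b$ and $\bw=(t^a,1^b)$. The \emph{bidegree} of a subset $I\subseteq\{1,\ldots,m\}$ is the pair formed by its numbers of elements $\leq a$ and $>a$.

\begin{prop}\label{Dictionary}{\bf (Relations and intertwiners).}
Let $D$ be a set of bidegrees containing all those of total degree at most $2$. Let $J^D\subseteq J$ be the ideal generated by the pieces of $J$ with bidegree in $D$. Let $\cF$ be the family of subsets with bidegree in $D$. Then the multiplicity of $[\alpha\,|\,\tilde\alpha]$ in $(P/J^D)_{a,b}$ is
$$\dim\Hom_{\cZ(\cF)}\big(L(\alpha)[\bw],\,L(\tilde\alpha)[\bw]\big).$$
\end{prop}

\begin{proof}
Take $\dim V=\dim W=n\geq at+b$, so that no relevant Schur functor vanishes. Regard $S$ as the ring of polynomial functions on $\End(\C^n)$. Then $R_k$ is the space of matrix coefficients of $\bigwedge^k\C^n$. For $I\subseteq\{1,\ldots,m\}$, put
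$$U_I=\bigotimes_{i\in I}{\textstyle\bigwedge^{w_i}}\C^n,\qquad\text{so that}\qquad\bigotimes_{i\in I}R_{w_i}=\End(U_I)^*.$$
Write $U$ for the product of all $m$ factors.

Let $K_I\subseteq\End(U_I)^*$ be the kernel of the multiplication map to $S$. Its annihilator $K_I^\perp$ is the span of the operators by which elements of $\GL_n$ act on $U_I$. By the double commutant theorem, $K_I^\perp$ is the commutant of $\End_{\GL_n}(U_I)$.

By Howe duality, every element of $\End_{\GL_n}(U_I)$ is induced by an element of $\mathcal U(\gl_I)$, and hence by the weight zero part of that element. So $\End_{\GL_n}(U_I)\otimes1$ is the image of $\cZ_I$ in $\End(U)$.

The kernel of the surjection $\End(U)^*\to(P/J^D)_{a,b}$ is the sum of the spaces $K_I\otimes\End(U_{I^c})^*$ for $I\in\cF$. Here the commutativity relations of $P$ are included, since $\cF$ contains all pairs. Taking annihilators gives
$$(P/J^D)_{a,b}^*=\bigcap_{I\in\cF}K_I^\perp\otimes\End(U_{I^c})=\End_{\cZ(\cF)}(U).$$
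This identification is compatible with left and right multiplication by $\GL_n$. Now apply (\ref{Howe}).
\end{proof}

\begin{thm}\label{Eqns}{\bf (The equations of $\cR_t$ and $A_t$).}
The space of minimal generators of $J$ is the direct sum of the representations (a), (b) and (c) of the introduction and their mirror images. Those in (b) and (c), with their mirror images, are the minimal relations of $A_t$.
\end{thm}

\begin{proof}
Let $D$ consist of $(3,0)$ and the bidegrees of total degree at most $2$. By Propositions \ref{Mixed} and \ref{Dictionary} and Schur's lemma,
$$(P/J^D)_{a,b}\cong\bigoplus_{L(\alpha)[\bw]\neq0}[\alpha\,|\,\alpha].$$
This surjects onto $(P/J)_{a,b}$, the space of matrix coefficients of $U$. By (\ref{Howe}) that space has the same decomposition. Hence $J=J^D$.

There are no relations in total degree $\leq 1$ or in bidegree $(0,2)$. It remains to examine three bidegrees.

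\medskip
\noindent{\bf Bidegree $(1,1)$.} The space $P_{1,1}=R_t\otimes R_1$ is the sum of the four representations $[\alpha\,|\,\tilde\alpha]$ with $\alpha,\tilde\alpha\in\{(t+1),(t,1)\}$. The two with $\alpha=\tilde\alpha$ survive in $\cR_t$. This gives (a).

\medskip
\noindent{\bf Bidegree $(2,0)$.} We have $\bigwedge^tV\otimes\bigwedge^tV=\bigoplus_{u=0}^t\bS_{(t+u,t-u)'}V$, and exchanging the two factors acts on the $u$th summand by $(-1)^u$. So $\Sym^2R_t$ is the sum of the $[t+u,t-u\,|\,t+v,t-v]$ with $u\equiv v\pmod2$. Those with $u=v$ survive. This gives (b).

\medskip
\noindent{\bf Bidegree $(3,0)$.} Let $D'$ be the set of bidegrees of total degree at most $2$. The minimal generators in this bidegree form the kernel of $(P/J^{D'})_{3,0}\to(P/J)_{3,0}$. By Propositions \ref{Pairs} and \ref{Dictionary}, the source consists of one copy of each $[\alpha\,|\,\alpha]$, together with one copy of each representation in (c) and of its mirror image. The target consists of the $[\alpha\,|\,\alpha]$. This gives (c).

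\medskip
The last statement follows because $A_t=\bigoplus_a(\cR_t)_{a,0}$. The result for matrices of any finite size follows by evaluation.
\end{proof}

\begin{rem}{\bf (Why the cubics are needed).}
The relations (c) can be seen geometrically. When $n=2t$, the Hodge star $*$ identifies $\bigwedge^t\C^n$ with its dual. Every component of $(\bigwedge^t\C^n)^{\otimes2}$ is self-dual under $\mathrm{SL}_n$, so the operators $*\circ\bigwedge^tg$ satisfy all the quadratic relations. On the third tensor power, these operators carry each component to its dual. The dual pairs of distinct components are precisely the pairs in (c). So none of these cubics is a consequence of the quadrics.
\end{rem}

\section{The Noetherian property}

Now let $X$ be generic, symmetric or skew.

\begin{thm}\label{Noeth}{\bf (Algebras of minors are Noetherian).}
The tca $B(\bt)$ is Noetherian for every list $\bt=(t_1,\ldots,t_s)$.
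\end{thm}

Write $B=B(\bt)$, and let $R=\bigoplus_iR_{t_i}\tau_i$ be its space of generators. Let $S_d$ be the part of $S$ of degree $d$ in the entries of $X$. Then $B$ is a subalgebra of
$$T=\bigoplus_{\ba\in\Z_{\geq0}^s}S_{\ba\cdot\bt}\,\tau^{\ba}.$$
In this section ``graded'' refers to the grading by $\ba$. The algebra $T$ is the degree zero part of $S[\tau_1,\ldots,\tau_s]$ when $\tau_i$ is given degree $-t_i$. It is therefore Noetherian, by Theorem \ref{NSSthm} and Lemma \ref{Perm}.

We prove Theorem \ref{Noeth} by induction on $h=\max_it_i$. If $h=1$ then $B=T$. So let $h\geq2$, and assume the theorem for smaller $h$.

\subsection{Depth}

Fix $j$ with $1\leq j<h$. Write $V=V_0\oplus V'$ and $W=W_0\oplus W'$, where $V_0$ and $W_0$ have dimension $j$. In the skew case take $\dim V_0=2j$. In the symmetric and skew cases, omit $W$. Let $X_0$ be the corresponding square corner of $X$.

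\begin{defn}{\bf (Weight and depth).}
A vector of degree $\ba$ that is homogeneous of total degree $d$ in $V'$ and $W'$ has \emph{$j$--weight}
$$\tfrac12d-\sum_ia_i(t_i-j)_+.$$
For a component $Z$ of degree $\ba$, let $\delta_j(Z)$ be the least $j$--weight that occurs in $Z$. The \emph{depth} of $Z$ is $\delta(Z)=\min_{1\leq j<h}\delta_j(Z)$. A graded representation is \emph{shallow} if the depths of its components are bounded above.
\end{defn}

The least degree in $V'$ occurring in $\bS_\lambda(\C^j\oplus V')$ is $\gamma_j(\lambda)$. In all three cases, therefore,
$$\delta_j(S[\lambda]\tau^\ba)=\gamma_j(\lambda)-\sum_ia_i(t_i-j)_+.$$
By Theorem \ref{Products}, $B$ is the sum of the components of $T$ of depth at least $0$.

Let $Z$ be a component of $Z_1\otimes Z_2$, where $Z_1$ and $Z_2$ are irreducible, and let $|Z_2|$ be the degree of $Z_2$ as a polynomial functor. Then
\begin{equation}\label{Ineq}
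\delta(Z_1)+\delta(Z_2)\;\leq\;\delta(Z)\;\leq\;\delta(Z_1)+|Z_2|.
\end{equation}
The first inequality holds because weights add. The second holds because the Young diagrams of $Z$ arise from those of $Z_1$ by adding $|Z_2|$ boxes. Shallow representations are thus closed under subquotients, extensions, and tensor products with graded representations of finite length.

\begin{lem}\label{TRT}
The representations $T/B$ and $T/RT$ are shallow.
\end{lem}

\begin{proof}
The components of $T/B$ have negative depth. Let $S[\lambda]\tau^\ba$ be a component of $T/RT$ with $\ba\neq0$. Choose $i$ with $a_i>0$. Then $S[\lambda]$ is not contained in $I_{t_i}$, so $t_i\geq2$ and $\lambda$ has fewer than $t_i$ rows. For $j=t_i-1$ we get $\gamma_j(\lambda)=0$, and so $\delta_j(S[\lambda]\tau^\ba)\leq-a_i<0$.
\end{proof}

\subsection{Finite generation}

Fix a finite length representation $E$, placed in degree $\ba=0$. Put
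$$F=B\otimes E\;\subseteq\;\widetilde F=T\otimes E.$$

\begin{lem}\label{Shallow}{\bf (Components of bounded depth are finitely generated).}
Let $M\subseteq F$ be a graded $B$--submodule, and let $c\geq0$. There is a finitely generated graded submodule $M_0\subseteq M$ such that every component of $M/M_0$ has depth greater than $c$.
\end{lem}

\begin{proof}
Fix $j$, and regard all objects as polynomial functors of $V'$ and $W'$. Each generator of $B$ is a $t_i$--minor times $\tau_i$, and has $j$--weight at least $0$. The weight is $0$ in exactly two cases:
\begin{itemize}
\item $t_i\leq j$, and the minor is a minor of $X_0$;
\item $t_i>j$, and the minor uses all the rows and columns of $X_0$.
\end{itemize}
Let $B'$ be the subalgebra generated by the generators of weight $0$.

There are finitely many generators of the first kind, and they are invariant. A minor of the second kind is $\det X_0$ times a $(t_i-j)$--minor of the Schur complement of $X_0$ in $X$. In the skew case, replace $\det X_0$ by the Pfaffian of $X_0$. The Schur complement is a matrix of the same kind as $X$, on the spaces $V'$ and $W'$.

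Let $\bt'$ be the list of those $t_i-j$ that are positive. Substitute the Schur complement for the matrix defining $B(\bt')$, and absorb the factor $\det X_0$ into each $\tau_i$. This exhibits $B'$ as a quotient of $B(\bt')[z_1,\ldots,z_l]$, for some invariant variables $z_k$. By induction and Lemma \ref{Perm}, $B'$ is Noetherian.

Let $F^{\leq c}$ be the sum of the weight spaces of $F$ with $j$--weight at most $c$. It is a $B'$--module. The other generators of $B$ have weight at least $\frac12$, and the weights of $E$ are nonnegative. So $F^{\leq c}$ is spanned over $B'$ by products of an element of $E$ with at most $2c$ generators. It is thus finitely generated. Hence $M\cap F^{\leq c}$ is generated over $B'$ in finitely many degrees $\ba$.

Do this for each $j$, and let $M_0$ be the $B$--submodule generated by the pieces of $M$ in all the degrees that arise. Each graded piece of $F$ has finite length, so $M_0$ is finitely generated. For every $j$, the quotient $M/M_0$ has no nonzero vector of $j$--weight at most $c$.
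\end{proof}

\begin{lem}\label{Deep}{\bf (Comparison with a $T$--module).}
Let $M\subseteq F$ be a graded $B$--submodule. Suppose that $M$ is contained in a graded $T$--submodule $N\subseteq\widetilde F$ such that $N/M$ is shallow. Then $M$ is finitely generated.
\end{lem}

\begin{proof}
Since $T$ is Noetherian, $N$ is a quotient of $T\otimes E_1$ for some graded $E_1$ of finite length. Then $N/RN$ is a quotient of $(T/RT)\otimes E_1$, and is shallow by Lemma \ref{TRT}. Also $RN/RM$ is a quotient of $R\otimes(N/M)$, so it is shallow. Hence $N/RM$ is shallow, and so is its subrepresentation $M/RM$.

Let $c\geq0$ bound the depths of the components of $M/RM$, and choose $M_0$ as in Lemma \ref{Shallow}. A component of $M/(M_0+RM)$ would have depth both at most $c$ and greater than $c$. Hence $M=M_0+RM$, and $M=M_0$ by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Noeth}]
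It suffices to prove the ascending chain condition for submodules of $F$. Two nested submodules are equal if they have the same leading terms with respect to a monomial order on the degrees $\ba$. So it is enough to show that every graded submodule $M\subseteq F$ is finitely generated.

Let $\fp$ be the sum of the components of $T$ of depth at least $1$. By (\ref{Ineq}), $\fp$ is an ideal of $B$. Since $T/\fp$ is shallow, Lemma \ref{Deep} shows that $\fp$ is finitely generated. Each $\fp^i/\fp^{i+1}$ is then a quotient of the tensor product of $B/\fp$ with a representation of finite length. Therefore $B/\fp^c$ is shallow for every $c$.

Now put $N=TM$ and $\overline M=N\cap F$. The quotient $N/\overline M$ embeds in $(T/B)\otimes E$, so it is shallow. By Lemma \ref{Deep}, $\overline M$ is finitely generated over $B$.

The generators of $\overline M$ lie in $T'M$, where $T'$ is a finite sum of graded pieces of $T$. Choose $c\geq0$ such that every component of $T'$ has depth at least $-c$. By (\ref{Ineq}) we have $\fp^cT'\subseteq B$, and hence $\fp^c\overline M\subseteq M$.

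So $\overline M/M$ is a finitely generated $B/\fp^c$--module, and is therefore shallow. It follows that $N/M$ is shallow. A last application of Lemma \ref{Deep} shows that $M$ is finitely generated.
\end{proof}

\section{An application: stability of syzygies}

\begin{cor}\label{Stab}{\bf (Syzygies are representation stable).}
For each $i$ and $\bt$, the polynomial functor $\Tor_i^{\Sym(R)}(B(\bt),\C)$ has finite length. Its values at $V=W=\C^n$ vanish above a degree independent of $n$, and their dimension is a polynomial in $n$. They form a finitely generated, uniformly representation stable $\FIW$--module for each family of classical Weyl groups.
\end{cor}

\begin{proof}
The Koszul complex exhibits this Tor group as a subquotient of the finitely generated $B(\bt)$--module $\bigwedge^iR\otimes B(\bt)$. By Theorem \ref{Noeth} it is finitely generated. It is killed by $R$, so it has finite length. This gives the degree bound and the polynomial dimension.

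Its values at $\C^n$ form a direct summand of a finite sum of tensor powers of the canonical $\FIW$--module $\{\C^n\}$. This is finitely generated by \cite[Section 5.1]{Wi}, and uniformly representation stable by \cite[Section 4.4]{Wi}.
\end{proof}

For $i=1$ and $X$ generic, Theorem \ref{Eqns} gives this functor explicitly for $A_t$ and $\cR_t$. In the symmetric and skew cases, Corollary \ref{Stab} bounds the degrees of the relations in terms of $t$ alone, but gives no explicit bound.

\begin{cor}{\bf (Artin--Rees, uniformly in the size of the matrix).}
Let $M$ be a finitely generated equivariant $S$--module, and let $N$ be a submodule. There is a constant $c$ such that
$$I_t^aM\cap N=I_t^{a-c}\,(I_t^cM\cap N)$$
for all $a\geq c$ and all sizes of the matrix $X$.
\end{cor}

\begin{proof}
The $\cR_t$--module $\bigoplus_a(I_t^aM\cap N)$ is a submodule of the finitely generated module $\bigoplus_aI_t^aM$. By Theorem \ref{Noeth} it is generated in degrees $a\leq c$ for some $c$.
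\end{proof}

\begin{problem}
Find the minimal relations among the $t$--minors of a symmetric matrix and among the $2t$--Pfaffians. Decide whether every finitely generated equivariant subalgebra of $S$ is Noetherian.
\end{problem}

\end{document}
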